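\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\eps{\varepsilon}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\bG{\mathbf G}\def\fq{\mathfrak q}\def\fd{\mathfrak d}\def\fE{\mathfrak E}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}

\title[Cubic NLS on $\R^3$ with white noise]
{Three dimensional cubic Schr\"odinger equation with spatial white noise potential and unprepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, almost surely, the defocusing cubic NLS on $\R^3$ with a white noise potential has a unique global solution for every datum which is the sum of a test function and of a function of finite energy. For this equation test functions have infinite energy and just miss the scaling critical regularity. The proof rests on the diffusive decay of the high frequency waves created by the noise.
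\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main result}
This paper deals with the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu=-\Delta u+\xi u+|u|^2u,\quad u(0)=u_0,\quad (t,x)\in\R\times\R^3,
\end{equation}
where $\xi$ is a real white noise on $\R^3$. Our goal is to solve it globally and uniquely, for data which need not be adapted to the noise.

The linear part has to be renormalized. Let $\chi\geq0$ be smooth, radial, of integral one and supported in $\{|x|<1/2\}$. Set $\chi_\eps=\eps^{-3}\chi(\cdot/\eps)$, $\xi_\eps=\chi_\eps*\xi$ and
\begin{equation}\label{ceps}
H_\eps=-\Delta+\xi_\eps+c_\eps,\qquad c_\eps=\int\frac{\chi_\eps*\chi_\eps(x)}{4\pi|x|}\,dx+O(\log^2\eps).
\end{equation}
The constants $c_\eps$, given in Section~\ref{sec:ren}, only affect the phase of the solutions. As $\eps\to0$ along dyadic numbers, $H_\eps$ converges a.s. in the strong resolvent sense to a self-adjoint operator $H$. This is the Anderson Hamiltonian, whose spectrum is $\R$ (see \cite{HsL}). For $0<a\leq1/4$ and a large random $K_a$, the operator $H_a=H+K_a\jp x^a$ is positive. We call its form domain $\cH_a$ the energy space. The facts that we use about these objects are proved in Section~\ref{sec:facts}.

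On $\T^2$ the cubic equation was solved by Debussche and Weber \cite{DW}, and higher powers were reached by Tzvetkov and Visciglia \cite{TV1,TV2}. The plane is treated in \cite{DM,DLTV,MZ2}. These global results require well-prepared data, which contain the exponential of a random field as a factor, and \cite{TV1} asks whether this assumption can be removed. Deterministic data are allowed in \cite{MZ1,MZ2}, in dimension two and locally in time. In dimension three, local solutions on $\T^3$ with data in the domain of $H$ are built in \cite{GUZ}. On $\R^3$, Mouzard and Zachhuber \cite{MZ2} obtain finite energy solutions by compactness, and prove uniqueness when the cubic term is replaced by a sufficiently smoothing Hartree term.

By a solution of \eqref{NLS} we mean a function $u\in C(\R;L^2)$ such that
\begin{equation}\label{class}
\text{for every $T$ there is $\theta>0$ with}\quad \jp x^\theta u\in L^4_x\big(\R^3;L^\infty_t(-T,T)\big),
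\end{equation}
and $i\partial_tu=Hu+|u|^2u$ in the dual of $D(H)$. This makes sense because $D(H)\subset\jp x^\theta L^4$ for every $\theta>0$.

\begin{theorem}\label{main}
There is an event of probability one on which the following holds. For every $\varphi\in C_c^\infty(\R^3)$ and every $w_0\in\bigcup_{a>0}\cH_a$, the problem \eqref{NLS} with $u_0=\varphi+w_0$ has a unique global solution $u$. For small $a>0$ and every $T$,
$$u-e^{-itH}\varphi\in L^\infty([-T,T];\cH_a).$$
On bounded subsets of $\cH_a$ the map $w_0\mapsto u$ is Lipschitz from $L^2$ to $C([-T,T];L^2)$. Finally, let $u_{n,\eps}$ solve
\begin{equation}\label{approx}
i\partial_tu=H_\eps u+F_n(u),\quad u(0)=u_0,\qquad F_n(u)=\frac{|u|^2u}{1+|u|^2/n}.
\end{equation}
Then $u=\lim_{n\to\infty}\lim_{\eps\to0}u_{n,\eps}$ in $C([-T,T];L^2)$, with $\eps$ dyadic.
\end{theorem}

To our knowledge this is new even for $\varphi=0$, where it gives global well-posedness in the energy space. Notice that the datum in \eqref{approx} is not modified. We do not prove that the two limits can be exchanged, and we claim uniqueness only in the class \eqref{class}.

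\subsection{The splitting of the linear flow}
We begin with a formal discussion. Since $H\varphi\approx\xi\varphi$, the part of $\varphi$ at energy $N^2$ is a random wave of amplitude $N^{-1/2}$ on the support of $\varphi$. So $\varphi$ just fails to belong to $D(|H|^{1/4})$, the analogue of the critical space $H^{1/2}$. The energy of $u-e^{-itH}\varphi$ can be controlled if the time integral of this amplitude is slightly smaller than $N^{-1}$. Now the wave has speed $N$ and mean free path one. At time $t$ it should have diffused over a ball of radius $\jp{Nt}^{1/2}$, so its amplitude should have gained a factor $\jp{Nt}^{-3/4}$. Any exponent larger than $1/2$ is enough, and we obtain $15/28$.

\begin{theorem}\label{lin}
Let $\delta=1/2000$. Almost surely the following holds.

{\rm (i)} For every $\theta>0$ and uniformly in $E\in\R$,
$$\|\jp x^{-\theta}(H-E-i)^{-1}\jp x^{-\theta}\|_{L^{4/3}\to L^4}\lesssim\jp E^{-\delta}.$$

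{\rm (ii)} For every $\varphi\in C_c^\infty$ and $T>0$ we have $e^{-itH}\varphi=\sum_N(Z_N+y_N)$ in $C([0,T];L^2)$, with $N\geq 1$ dyadic, where $(i\partial_t-H)y_N=f_N=f_N^1+f_N^2$ and all terms are smooth in $t$. For every $\nu>0$ and all small $a>0$ we have on $[0,T]$, with $\partial=N^{-2}\partial_t$ and $j=0,1$,
\begin{gather*}
\|\jp x^a\partial^jZ_N(t)\|_{\infty}\lesssim N^{-\frac12+\nu}\jp{Nt}^{-\frac{15}{28}},\qquad
\|\jp x^a\partial^jZ_N(t)\|_{2}\lesssim N^{-\frac12+\nu},\\
\|\jp x\partial^jf^1_N\|_{L^2_{t,x}}\lesssim N^{-1+\nu},\quad
\|\jp x^a\partial^jf^2_N\|_{L^2_{t,x}}\lesssim N^{-1-\frac\delta2},\quad
\|y_N(t)\|_{\cH_a}\lesssim N^{-\frac\delta4}.
\end{gather*}
\end{theorem}

The argument has four stages:
\begin{enumerate}
\item pointwise bounds for the resolvent at $E+i$, $E\sim N^2$ (a local law);
\item decay of the return probability during $N$ collisions;
\item the splitting of Theorem~\ref{lin};
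\item an energy estimate for $u-\sum Z_N$.
\end{enumerate}
After rescaling, (1) and (2) concern a potential of strength $\lambda=N^{-1/2}$ up to times $\lambda^{-4}$. Diffusion up to times $\lambda^{-2-c}$ is proved in \cite{ESY,BDH}, and the recent preprints \cite{OA,QD,DB} go much further for lattice models. We do not use these results. We do borrow the self-consistent equation for the squared resolvent from \cite{EKYY,BDH}, and our interpolation in the coupling constant appears in \cite{MPR}. The error terms are handled by Lemma~\ref{sko}: as a function of the noise in one unit cube, the resolvent behaves like a polynomial of degree $N^{0+}$.

The exponential transform comes from \cite{HaL}, and its use for the quadratic form from \cite{GUZ,MvZ,MO}. Stage (4) follows the scheme of \cite{BT,Do}, except that regularity in time replaces regularity in space, which the noise destroys. The norms used for uniqueness are inspired by \cite{Ka,KPV}.

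\subsection{Notations}
We write $\|\cdot\|_p$ for the $L^p$ norm in space, and $\|\cdot\|$ for the operator norm on $L^2$. The letter $Q$ stands for a unit cube and $|f|_p=\sup_Q\|f\|_{L^p(Q)}$. Scalar products are antilinear on the left. Operators are identified with their kernels. A function $B$ written to the left of an operator or of a vector is a row, so that $B\psi=\int B\psi$. In Sections~\ref{sec:facts}--\ref{sec:main} the implicit constants may depend on the noise.

\subsection{Plan of the remaining part of the paper}
Section~\ref{sec:prob} carries out the high energy analysis on a large torus. Section~\ref{sec:facts} collects deterministic properties of $H$, and Theorem~\ref{lin} is deduced in Section~\ref{sec:lin}. The a priori bounds are in Section~\ref{sec:energy}, and Theorem~\ref{main} is proved in Section~\ref{sec:main}. The renormalization is postponed to Section~\ref{sec:ren}.

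\section{Probabilistic results}\label{sec:prob}
We need the following quantitative version of the usual renormalization.

\begin{prop}\label{ren}
There are $\nu_0>0$ and constants $c_\eps$ as in \eqref{ceps} with the following property. For every $q<\infty$ there are real stationary fields $Y_\eps,b_\eps,b^0_\eps$, $0\leq\eps\leq\frac12$, such that for $\eps>0$ the form of $H_\eps$ is
$$\fq_\eps(u,v)=\int\overline{\nabla_\eps u}\cdot\nabla_\eps v+b_\eps\cdot(v\,\overline{\nabla_\eps u}+\bar u\,\nabla_\eps v)+b^0_\eps\,\bar uv,\qquad\nabla_\eps u=e^{Y_\eps}\nabla(e^{-Y_\eps}u).$$
Moreover $\Xi_\eps=(e^{Y_\eps},e^{-Y_\eps},b_\eps,b^0_\eps)$ satisfies $\Xi_\eps=O(1)$ and $\Xi_\eps-\Xi_0=O(\eps^{\nu_0})$ in $L^q(\Omega;C^{1/4}(Q))$.
\end{prop}

For $\eps\geq0$ and real, Lipschitz, compactly supported $\rho$, a direct computation gives
\begin{equation}\label{ims}
\begin{gathered}
\Re\fq_\eps(\rho^2u,u)=\fq_\eps(\rho u,\rho u)-\|u\nabla\rho\|_2^2,\qquad
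\Im\fq_\eps(\rho u,u)=\Im\int\bar u\,\nabla_\eps u\cdot\nabla\rho,\\
\fq_\eps(u,u)\geq\tfrac12\|\nabla_\eps u\|_2^2-\int(2|b_\eps|^2+|b_\eps^0|)|u|^2.
\end{gathered}
\end{equation}

Fix integers $A_1,A_2\geq10$. For large dyadic $N$ let $\eps=N^{-A_1}$, $L=N^{A_2}$ and $\T=(\R/L\mathbb Z)^3$. The white noise on $\T$ is the restriction of $\xi$ to $[-L/2,L/2)^3$. For $E\in[N^2/8,8N^2]$ we set
$$z=E+i,\qquad\kappa=\sqrt z+\frac i{8\pi},\qquad G=(-\Delta+\xi_\eps+c_\eps-z)^{-1}\ \text{ on }L^2(\T).$$
We write $X\prec Y$ if $\mathbb P(|X|>N^\nu Y)\leq N^{-D}$ for all $\nu,D>0$ and large $N$, uniformly in all parameters. We say that $X\prec Y$ on an event if this holds after intersection with that event. A quantity is negligible if it is $\prec N^{-D}$ for all $D$.

\begin{prop}\label{prob}
{\rm (a)} We have $G(x,y)\prec1+|x-y|^{-1}$ and $\|G\|_{L^{4/3}\to L^4}\prec N^{-1/600}$.

{\rm (b)} Let $\varphi$ be supported in a fixed ball, with $\|\varphi\|_{C^2}\leq1$. Then
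$$G\varphi=-\kappa^{-2}\varphi+\zeta+Gh,\qquad\|\jp x^jh\|_2\prec N^{-2}\ \text{ for all }j.$$
If $F$ is smooth and supported in $[1/4,4]$, and $|t|\leq T$, then the function $\int F(E/N^2)e^{-itE}\zeta\,dE$ has $L^\infty$ norm $\prec N^{-1/2}\jp{Nt}^{-15/28}$ and $L^2$ norm $\prec N^{-1/2}$.
\end{prop}

The proof is divided into several statements.

\subsection{Gaussian integration by parts}
Let $M=(-\Delta-\kappa^2)^{-1}$. Its kernel is $M(x-y)$ with $M(x)=e^{i\kappa|x|}/4\pi|x|$, up to periodization terms of size $e^{-cL}$ which we omit. Below, $M^2$ is the square of this function. For $|h|\leq\eps$ and $j\geq0$,
\begin{equation}\label{Mbd}
\|M\|\lesssim N^{-1},\quad\|M(\cdot+h)-M\|_2\lesssim N\eps^{1/2},\quad\sup_q|\partial_\kappa^j\widehat{M^2}(q)|\prec N^{-1}.
\end{equation}
The last bound follows from $\widehat{M^2}(q)=\frac i{8\pi}\int_{-1}^1(2\kappa+\tau|q|)^{-1}d\tau$.

We insert a parameter $\lambda\in[0,1]$. Let $U=\lambda\xi_\eps$. Its covariance $C=\lambda^2\chi_\eps*\chi_\eps$ is nonnegative and supported in $\{|x|\leq\eps\}$. Let
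$$\mu=\lambda^2(c_\eps+\kappa^2-z),\quad G=(M^{-1}+U+\mu)^{-1},\quad\Gamma=-MUM,\quad R=G-M-\Gamma.$$
Thus $G$ is the resolvent of a real Schr\"odinger operator at a point of imaginary part at least one, and its kernel is symmetric. It equals $M$ for $\lambda=0$, and the previous $G$ for $\lambda=1$.

Two remarks will be used without further mention. First, with $\tilde U=U+\mu$ we have $G=M-M\tilde UM+M\tilde UG\tilde UM$. Hence $G-M$, and the quantities built from it below, are bounded and H\"older continuous in all parameters by powers of $N$, in every $L^q(\Omega)$. By a net argument our estimates hold simultaneously for all values of the parameters. Second, $M$ decays exponentially. Variables linked by factors $M$ or $C$ can therefore be confined to a ball of radius $\log^2N$ with a negligible error, and summing over the unit cubes of such a ball does not affect $\prec$.

Computing the variance of the Gaussian field $\Gamma$ we get
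\begin{equation}\label{Gam}
\Gamma(x,y)\prec e^{-c|x-y|}(\eps+|x-y|)^{-1/2}.
\end{equation}
For a kernel $A$ let $S[A](x,y)=C(x-y)A(x,y)$. Set
$$m=\int C(x)M(x)\frac{\sin\kappa|x|}{\kappa|x|}\,dx,\qquad\Upsilon=M(S[M]-m).$$
Since $\kappa^2-z=i\kappa/4\pi+O(1)$, \eqref{ceps} gives $m-\mu\prec1$. By the mean value property for the Helmholtz equation, the kernel of $\Upsilon$ vanishes for $|x|>\eps$. It is bounded by a multiple of $(\eps|x|)^{-1}$, so its $L^1$ norm is $O(\eps)$.

Let $e_w$ be the multiplication by $\delta_w$, and $\partial_w$ the derivative with respect to $U(w)$, so that $\partial_wG=-Ge_wG$. For a random function $\Phi(w)$ let $\fd\Phi$ be the Skorokhod integral of $\lambda\chi_\eps*\Phi$. Thus
\begin{equation}\label{wick}
\int U\Phi=\fd\Phi+\iint C(w-w')\,\partial_{w'}\Phi(w)\,dw\,dw'.
\end{equation}
Put $\Pi_w=S[Me_wM]$ and $P_w=e_w+\Pi_w$. For a kernel $A$ define
\begin{align*}
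[\Pi;A](y,w')&=\int C(w-w')(\Pi_wA)(y,w')\,dw,\\
[A;\Pi](w',y)&=\int C(w-w')(A\Pi_w)(w',y)\,dw,
\end{align*}
and let $V=S[R]+[\Pi;G]+m-\mu$.

\begin{lemma}\label{master}
Let $B'$ be a row, possibly random, $B=B'M$ and $\psi=G\delta_y$. Then
\begin{equation}\label{id}
B'\psi=B(y)-\fd(BP_\bullet\psi)-\mathcal T+BV\psi+B'\Upsilon\psi,
\end{equation}
where $\mathcal T=\iint C(w-w')(\partial_{w'}B)P_w\psi\,dw\,dw'$. If $B'$ is deterministic, then
\begin{equation}\label{idR}
B'R\delta_y=-\fd\big(Be_\bullet(G-M)\delta_y+B\Pi_\bullet\psi\big)+BV\psi+B'\Upsilon\psi.
\end{equation}
\end{lemma}
\begin{proof}
We have $B'\psi=B(y)-B(U+\mu)\psi$ and $\int U(w)P_w\,dw=U-S[\Gamma]$. By \eqref{wick},
$$B(U-S[\Gamma])\psi=\fd(BP_\bullet\psi)+\mathcal T-B\big(S[G]+[\Pi;G]\big)\psi.$$
This gives \eqref{id}. For \eqref{idR} we use $\fd(Be_\bullet M\delta_y)=BUM\delta_y=-B'\Gamma\delta_y$.
\end{proof}

If $|A(x,y)|\leq|x-y|^{-1}+A_1(x,y)$ with $A_1$ symmetric, then
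\begin{equation}\label{Pi}
|B\Pi_\bullet\psi|_2\lesssim|B|_{8/3}|\psi|_{8/3},\qquad\|[\Pi;A]\|+\|[A;\Pi]\|\prec1+\sup_y|A_1(\cdot,y)|_4.
\end{equation}
Indeed, a product of two translates of $M$ is bounded in $L^{4/3}$, so the first bound is Young's inequality. The second is Schur's test: we use H\"older's inequality for $A_1$, while $|x-y|^{-1}$ produces a kernel bounded by $e^{-c|y-w'|}(\eps+|y-w'|)^{-3}$. Only the bound $e^{-c|x|}/|x|$ on the two factors $M$ in $\Pi_w$ has been used.

We shall prove $R\prec1$ by continuity in $\lambda$. Fix a small $\varsigma>0$ and an even integer $r$, large in terms of $\varsigma,A_1,A_2$. Set
$$\Lambda=N^\varsigma,\qquad X=\Lambda^{-0.99r}\iint|R|^r,\qquad\Omega_l=\{X\leq2^{-l}\}.$$
By H\"older continuity $R\prec\Lambda$ on $\Omega_0$. Conversely, $\sup|R|\leq\Lambda^{0.98}$ implies $\Omega_l$ for any fixed $l$ and large $N$. The rest of this subsection will be used in two situations. During the continuity argument there is a single energy, and the estimates hold on some $\Omega_l$, where $l$ increases at each use of the next lemma. Afterwards they hold on all of $\Omega$, with $\lambda=\Lambda=1$, and several energies are allowed. Primes on $G,M,\Gamma,R,\kappa$ refer to a second energy $E'$.

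In both situations $G(x,y)\prec\Lambda+|x-y|^{-1}$, $\|V\|\prec\Lambda$, and
\begin{equation}\label{ward}
\jp{G'\delta_x,G\delta_x}\prec N\jp{E-E'}^{-1}.
\end{equation}
By the resolvent identity, \eqref{ward} reduces to $(G-G'^*)(x,x)\prec N$. Here $M$ contributes $O(N)$ and $R$ contributes $\Lambda$. The contribution of $\Gamma$ is Gaussian, with standard deviation at most $\|M^2-\bar M'^2\|_2\lesssim N^{1/2}$.

All the integrands $\Phi(w)$ below are sums of integrals of a fixed number of kernels $G,\Gamma$, or their conjugates, against deterministic kernels. If the random kernels are replaced by $1+|x-y|^{-1}$ and the others by their moduli, the result is $O(N^C)$ in $L^1(dw)$. The next lemma applies to such $\Phi$, which may take values in a Hilbert space.

\begin{lemma}\label{sko}
Let $1\leq\tau\leq\Lambda$ and $\beta\geq N^{-C}$ be deterministic. Assume that on $\Omega_l$ we have $\sup_y|G\delta_y|_2\prec\tau$ and $\|\chi_\eps*(1_Q\Phi)\|_2\prec\beta$. Then $\fd(1_Q\Phi)\prec\Lambda^{0.02}\tau\beta$ on $\Omega_{l+1}$.
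\end{lemma}
\begin{proof}
Up to sign and symmetrization, $\partial_{w_1}\cdots\partial_{w_j}G(x,y)$ is $G(x,w_1)\cdots G(w_j,y)$. Let $\gamma_j(x,y)$ be the square of its norm in $L^2((3Q)^j)$. Then
$$\gamma_j(x,y)=\int_{3Q}|G(x,w)|^2\gamma_{j-1}(w,y)\,dw,\qquad\int_{3Q}\gamma_j(w,y)\,dw\prec\tau^{2j+2}.$$
From $|G|^2\prec\Lambda^2+|x-y|^{-2}$ we obtain in turn, on $\Omega_l$,
$$\gamma_1\prec\Lambda^2\tau^2+|x-y|^{-1},\quad\gamma_2\prec\Lambda^2\tau^4+\big|\log|x-y|\big|,\quad\gamma_j\prec\Lambda^2\tau^{2j}\ \ (j\geq3).$$
Also $\partial_wR=-(G-M)e_wG-Me_w(G-M)$. With \eqref{Gam}, it follows that for all $j\geq1$ the $j$-th derivative of $R(x,y)$ has norm $\prec\Lambda\tau^j(1+|\log|x-y||)$.

Let $\mathcal D$ be the Malliavin derivative with respect to the noise in $2Q$. Let $\Theta$ be a smooth function of $X$, equal to $1$ on $\Omega_{l+1}$ and to $0$ outside $\Omega_l$. In the second situation take $\Theta=1$. H\"older's inequality in $(x,y)$ and $L^{6/r}\leq\Lambda^{0.01}$ give $\|\mathcal D^j\Theta\|\prec(\Lambda^{0.02}\tau)^j$ in Hilbert--Schmidt norm. Hence $\mathcal F=\Theta\,\lambda\chi_\eps*(1_Q\Phi)$ satisfies
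$$\|\mathcal F\|_{0,q}\prec\beta,\qquad\|\mathcal F\|_{j,q}\prec N^C(\Lambda^{0.02}\tau)^j,$$
where $\|\cdot\|_{j,q}$ are the Gaussian Sobolev norms defined by $\mathcal D$, and $C$ does not depend on $j$.

We now use Meyer's inequalities \cite[Chapter 4]{Sh}, conditionally on the noise outside $2Q$. For $1<q<\infty$ they state that the Skorokhod integral of $\mathcal F$ is bounded in $L^q$ by $\|\mathcal F\|_{1,q}$, and that $\|\mathcal F\|_{j,q}\sim\|(1+\mathcal N)^{j/2}\mathcal F\|_{0,q}$, with $\mathcal N$ the number operator. The moment inequality for fractional powers \cite[Section 2.6]{Pa} then gives
$$\|\mathcal F\|_{1,q}\lesssim\|\mathcal F\|_{0,q}^{1-1/j}\|\mathcal F\|_{j,q}^{1/j}\prec N^{2C/j}\Lambda^{0.02}\tau\beta.$$
On $\Omega_{l+1}$ we have $\Theta=1$ and $\mathcal D\Theta=0$, so the Skorokhod integral of $\mathcal F$ equals $\fd(1_Q\Phi)$ there. Since $j$ and $q$ are arbitrary, the lemma follows.
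\end{proof}

We next derive the equation for the intensity. Consider the probability density $p(u)=e^{-|u|/4\pi}(4\pi|u|)^{-2}$, and set $\cK_\alpha g(y)=\int g(y+u)e^{-i\alpha|u|}p(u)\,du$.

\begin{lemma}\label{ladder}
Let $E=k^2+2k\omega$ and $E'=k^2+2k\omega'$ with $k\sim N$ and $|\omega|,|\omega'|\leq2$. Let $\psi=G\delta_x$ and $\psi'=G'\delta_{x'}$. Let $g$ be supported in a ball of radius two, with $\|g\|_{W^{1,\infty}}\leq1$. Write $W=G'^*gM=W_0+W_1+W_2$ according to $G'=M'+\Gamma'+R'$. Then, with $d=|y-y'|$,
\begin{equation}\label{W}
|W_0(y',y)|\lesssim\frac{e^{-cd}}{1+Nd},\quad W_1(y',y)\prec\frac{(N^{-1}+d)^{-1/2}}N,\quad W_2(y',y)\prec\frac{\Lambda^C}N.
\end{equation}
Let $\Pi'_w=S[M'^*e_wW_0]$, $\Phi_0(w)=W(x',\cdot)P_w\psi$ and $\Phi_1(w)=\jp{\psi',\Pi'_w\psi}$. Then
\begin{equation}\label{lad}
\jp{\psi',g\psi}-\jp{C*\psi',(\cK_{\omega'-\omega}g)\psi}=W(x',x)-\fd(\Phi_0+\Phi_1)+\jp{\psi',(A+A')\psi}.
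\end{equation}
The operators $A,A'$ are linear in $g$ and have norm $\prec\Lambda^C/N$. The operator $A$ contains no random kernel at energy $E'$, and $A'$ contains none at energy $E$. Up to negligible errors, $W(y',\cdot)$, $\Phi_0$, $\Phi_1$, $A$ and $A'$ live within distance $\log^2N$ of the support of $g$.
\end{lemma}
\begin{proof}
Let $r_1,r_2$ be the distances to $y',y$, let $u=r_2-r_1$, $v=r_1+r_2$, and let $\phi$ be the angle around the axis. In these coordinates
$$W_0(y',y)=\frac1{32\pi^2d}\int_d^\infty\!\!\int_{-d}^d\int_0^{2\pi}g\;e^{i(\kappa+\bar\kappa')u/2+i(\kappa-\bar\kappa')v/2}\,d\phi\,du\,dv.$$
The exponential has modulus at most $e^{-v/8\pi}$, and $g$ has total variation $O(v)$ in $u$. Estimating directly, or integrating by parts once in $u$, we get the first bound. The kernel $W_1=-M'^*UW_0$ is Gaussian, and its variance gives the second. For the third we apply \eqref{idR} at energy $E'$ to $B'=(M^*\bar g)(y,\cdot)$. Then $|B(w)|\lesssim e^{-c|w-y|}/N|w-y|$, and we conclude by \eqref{Gam}, \eqref{Pi} and Lemma~\ref{sko} with $\tau=\Lambda$.

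Now apply \eqref{id} to $B'=\bar\psi'g$. Then $B=W(x',\cdot)$ and $\partial_wB=-\bar\psi'(w)W(w,\cdot)$, so that $-\mathcal T=\jp{\psi',(S[W]+[W;\Pi])\psi}$. By \eqref{wick},
$$\jp{\psi',S[W_1]\psi}=-\int U\Phi_1=-\fd\Phi_1+\jp{\psi',([G'^*;\Pi']+[\Pi';G])\psi}.$$
We have $\kappa-\bar\kappa'=\omega-\omega'+i/4\pi+O(1/N)$. Together with \eqref{Mbd}, this shows that $W_3(y',y)=W_0(y',y)-\cK_{\omega'-\omega}g(y)$ is $O(1/N)$ for $d\leq\eps$. Hence \eqref{lad} holds with
$$A=gMV+g\Upsilon+[\Pi';G],\qquad A'=S[W_2+W_3]+[W;\Pi]+[G'^*;\Pi'].$$
The norm bounds follow from \eqref{Mbd}, \eqref{W} and \eqref{Pi}, which also applies to $N\Pi'$.
\end{proof}

A general $g$ is cut by a partition of unity into pieces of the above kind. We write $\|g\|_*=\sum_Q\|g\|_{W^{1,\infty}(Q)}$, the sum being over lattice cubes.

\subsection{The local law}
Our test functions come from the random flight
$$\cK g(s,y)=\int g(s+|u|,y+u)\,p(u)\,du.$$
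If $\hat g(\alpha)=\int g(s)e^{i\alpha s}ds$, then $\widehat{\cK g}(\alpha)=\cK_\alpha\hat g(\alpha)$. On functions of $y$ alone $\cK=\cK_0$. Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $g_0\geq0$ be a translate of a fixed bump function, and let $4\leq n\leq N$. We set
$$g=\sum_{j\geq0}\vartheta(j/n)(\lambda^2\cK)^jg_0,\qquad g-\lambda^2\cK g=g_0-g_\sharp.$$

\begin{lemma}\label{walk}
{\rm (i)} If $g_0=g_0(y)$ is centered at $y_0$, then $\|g\|_*\lesssim n$, $|g|+|\nabla g|\prec\jp{y-y_0}^{-1}$ and $0\leq g_\sharp\lesssim n^{-3/2}$.

{\rm (ii)} If $g_0=g_0(s,y)$ is centered at $(s_0,y_0)$ and $\lambda=1$, then $\int\|\hat g(\alpha)\|_*d\alpha\prec1$ and $0\leq g_\sharp\lesssim n^{-5/2}$. If $n\geq N^\nu$ for some fixed $\nu>0$, then $g$ and $g_\sharp$ have negligible tails outside $s_0-20n\leq s\leq s_0+O(1)$.
\end{lemma}
\begin{proof}
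The steps are centered in space, and their durations are exponential with mean $4\pi$. This gives the localization in time. It also shows that $\cK^jg_0$ is negligible for $|y-y_0|\geq N^\nu\jp j^{1/2}$, so we may compute on $\R^3$. The multiplier of $\cK$ is
$$\hat p(\alpha,q)=\frac1{4\pi}\int_0^\infty e^{-r/4\pi-i\alpha r}\,\frac{\sin|q|r}{|q|r}\,dr.$$
It tends to zero at infinity and has modulus less than one away from the origin. Expanding at the origin we get
$$|\hat p(0,q)|\leq e^{-c\min(1,|q|^2)},\qquad|1-\hat p(\alpha,q)|\gtrsim\min(1,|\alpha|+|q|^2).$$
In case (i) we thus have $\|\cK^jg_0\|_{W^{1,\infty}}\lesssim\jp j^{-3/2}$. Also $\|\cK^jg_0\|_*\lesssim1$, and (i) follows.

In case (ii) we cut the sum smoothly into dyadic blocks $j\sim l$. By summation by parts, the multiplier of a block is $O(l(1+l|1-\hat p|)^{-10})$. Its integral against $\jp q|\hat g_0(\alpha,q)|$ is $O(l^{-3/2})$, and the block occupies $\prec l^{3/2}$ cubes. This proves the first bound. The function $ng_\sharp$ is such a block with $l=n$.
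\end{proof}

\begin{prop}\label{law}
For $\lambda=1$ we have $R\prec1$ and
$$\|G\delta_x\|^2_{L^2(Q)}\prec\jp{\operatorname{dist}(x,Q)}^{-1}+N^{-1/5},\qquad\|1_QG1_{Q'}\|^2\prec N^{-1/5}.$$
\end{prop}
\begin{proof}
In the first two steps $\lambda$ is arbitrary and we work on the events $\Omega_l$.

\step{First step: local $L^2$ bounds.}
Take $\omega=\omega'=0$, and $g$ as in Lemma~\ref{walk}(i) with $n=N^{4/5}$ and $g_0\geq1_Q$. Let $\mathcal R(x',x)$ be the right-hand side of \eqref{lad}. For a normalized piece of $g$, \eqref{W} and \eqref{Pi} show that $\Phi_0$ and $\Phi_1$ are $\prec\Lambda^C/N$ in $L^2$ of each cube. The only exceptions are the $O(1)$ cubes close to both $x$ and $x'$, where the bound is $\Lambda^CN^{-1/2}$. By Lemma~\ref{sko},
$$\mathcal R(x',x)\prec\jp{\operatorname{dist}(x,Q)}^{-1}(1+N|x-x'|)^{-1}+\Lambda^CN^{-1/5}.$$
Since $C\geq0$, for every $g_1\geq0$ we have
\begin{equation}\label{pos}
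\Re\jp{C*\psi,g_1\psi}\leq\lambda^2\jp{\psi,g_1\psi}+\eps\|\nabla g_1\|_\infty\|\psi\|_2^2.
\end{equation}
Taking $g_1=\cK g$ we obtain
$$\|Gf\|_{L^2(Q)}^2\prec n^{-3/2}\|Gf\|_2^2+|\jp{f,\mathcal Rf}|.$$
For $f=\delta_x$ we use \eqref{ward}. For $f\in L^2(Q')$ we use $\|G\|\leq1$ and the Hilbert--Schmidt norm of $\mathcal R$ on $Q'\times Q'$. This gives the last two claims with $\Lambda^CN^{-1/5}$ in place of $N^{-1/5}$. In particular, for small $\varsigma$, we may now take $\tau=1$ in Lemma~\ref{sko}.

\step{Second step: $R\prec\Lambda^{0.85}$.}
We know that $R\prec\Lambda$ and $|R\delta_y|_2\prec1$. Hence $|R\delta_y|_4\prec\Lambda^{1/2}$. Splitting the integrals at $|u-x|=\Lambda^{-2/3}$ we also get
\begin{equation}\label{morrey}
\int_Q\frac{|R(u,y)|^2}{|u-x|^2}du\prec\Lambda^{4/3},\qquad\int_Q\frac{|G(u,y)|^2}{|u-x|}du\prec\Lambda^{2/3}+\big|\log|x-y|\big|.
\end{equation}
So \eqref{idR} with $B'=\delta_x$, \eqref{Pi} and Lemma~\ref{sko} yield $R-MS[R]G\prec\Lambda^{0.7}$ pointwise.

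To replace the last factor $G$ by $M$, we apply \eqref{id} to $B'=M(x,\cdot)S[R]$. We have $\|B'\|_2+\|B\|_\infty\prec\Lambda$ and $\|B\|_2\prec\Lambda/N$. By the same splitting of integrals, every term on the right of \eqref{id} other than $B(y)$ and $\mathcal T$ is $\prec\Lambda^CN^{-1/3}$. With $\tilde G=|G|+|M|$,
\begin{gather*}
|\mathcal T|\leq\int|M(x,u)|\,\tilde G(u,w')\cdot\tilde G(w',u')\,|\psi(v')|\,d\pi,\\
d\pi=C(u-u')\,|M(u',v)|\,C(w-w')\,|P_w(v,v')|,
\end{gather*}
where all six variables are integrated. We use the Cauchy--Schwarz inequality for $\pi$, separating the factors at the dot. In the first integral, integration in $v',v,u',w$ leaves at most $(\eps+|u-w'|)^{-1}$. In the second we integrate in the order $u,u',w',(w,v),v'$. By \eqref{morrey} both are $\prec\Lambda^{2/3}$. Therefore
\begin{equation}\label{stab}
R-MS[R]M\prec\Lambda^{0.7}.
\end{equation}
For $|h|\leq\eps$ let $R_h(x)=R(x,x+h)$. By \eqref{stab} and \eqref{Mbd},
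$$R_h-\int C(h')\,M^2*R_{h'}\,dh'\prec\Lambda^{0.7}.$$
The bound on $\widehat{M^2}$ gives $|R_h|_2\prec\Lambda^{0.7}$, and so $|R_h|_4\prec\Lambda^{0.85}$. By H\"older's inequality the kernel of $MS[R]M$ is then $\prec\Lambda^{0.85}$, and \eqref{stab} concludes this step.

\step{Third step: conclusion.}
Outside an event of probability $O(N^{-D})$, and for all $\lambda$, the bound $\sup|R|\leq\Lambda^{0.98}$ implies $\sup|R|\leq\Lambda^{0.9}$. Since $R$ is continuous in $\lambda$ and vanishes for $\lambda=0$, this bound holds for $\lambda=1$. As $\varsigma$ is arbitrarily small, the proof is complete.
\end{proof}

From now on $\lambda=\Lambda=1$. By \eqref{ward} and Schur's test,
\begin{equation}\label{mass}
\Big\|\int c(E)\,G\delta_x\,dE\Big\|_2^2\prec N\|c\|^2_{L^2(dE)}.
\end{equation}

\subsection{The return probability}
Let $\eta$ range over a bounded set of smooth functions supported in $[-1,1]$. A subscript $\omega$ refers to the energy $k^2+2k\omega$. Set
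$$\psi_\omega=\eta(\omega)G_\omega\delta_x,\qquad\Psi(s)=\int e^{-i\omega s}\psi_\omega\,d\omega.$$
The variable $s=2kt$ is time in units of the mean free time.

\begin{prop}\label{return}
For $|s|\lesssim N$ we have $|\Psi(s)|_2^2\prec\jp s^{-15/14}$.
\end{prop}
\begin{proof}
By \eqref{mass}, $\|\Psi(s)\|_2\prec1$ for all $s$. Since $\Psi$ is its own convolution with a Schwartz function, it suffices to bound averages over unit time intervals. Let $N^\nu\leq n\leq N$, $|s_0|\geq60n$ and $J=[s_0-30n,s_0+n]$. We claim that for $N^{-1}\leq\beta\leq1$,
\begin{equation}\label{claim}
\sup_Q\|\Psi\|_{L^2(J\times Q)}\prec\beta\quad\Longrightarrow\quad\iint g_0|\Psi|^2\prec n^{-3/2}+\frac{\beta^{1/2}}N,
\end{equation}
where $g_0$ is as in Lemma~\ref{walk}(ii).

Assume this for a moment. By Plancherel's theorem and Proposition~\ref{law} we can always take $\beta=1$. As $\nu$ is arbitrary, this gives $|\Psi(s)|_2^2\prec\jp s^{-3/2}+N^{-1}$, which is enough for $|s|\lesssim N^{5/7}$. For larger $|s_0|$ we take $n=N^{5/7}$. The bound just proved allows $\beta^2=n/N$, and then the right-hand side of \eqref{claim} is $2N^{-15/14}$.

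To prove the claim, apply \eqref{lad} with $x'=x$ to the function $\hat g(\omega'-\omega)$, multiply by $\bar\eta(\omega')\eta(\omega)$, and integrate in $\omega,\omega'$. The left-hand side becomes
$$\int\big(\jp{\Psi,g\Psi}-\jp{C*\Psi,(\cK g)\Psi}\big)\,ds.$$
By \eqref{pos} and Lemma~\ref{walk}(ii), its real part is at least $\iint g_0|\Psi|^2$, up to an error $\prec n^{-3/2}$. We must show that the right-hand side is $\prec\beta^{1/2}/N$.

Let $\tilde\Psi$ be defined as $\Psi$, with $G-M$ in place of $G$. Let $\tilde\eta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put
$$\psi^J_\omega=\frac{\tilde\eta(\omega)}{2\pi}\int_Je^{i\omega s}\tilde\Psi(s)\,ds.$$
We have $|\partial_\omega^jM_\omega(y)|\lesssim_je^{-c|y|}/|y|$. Thus $\Psi-\tilde\Psi$ is negligible on $J$, and the time profiles of $\psi^J$ and $\psi$ agree on $J'=[s_0-25n,s_0+n/2]$ up to a negligible error. By Plancherel's theorem, the function $y\mapsto\|\psi^J_\omega(y)\|_{L^2_\omega}$ is $\prec\beta$ in the norm $|\cdot|_2$. By \eqref{Gam} and $R\prec1$ it is $\prec1$ in $|\cdot|_6$. Hence it is $\prec\beta^{1/2}$ in $|\cdot|_3$.

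Consider a term which is linear in $\psi_\omega$, and which otherwise depends on $\omega$ only through $\hat g(\omega'-\omega)$, $M_\omega$ and $\cK_{\omega'-\omega}$. Insert $\tilde\eta(\omega)$, write $\hat g$ and $\psi_\omega$ as Fourier integrals, and integrate by parts in $\omega$. Up to a negligible error, the term only involves $\Psi(s)$ for $s\in J'$. So we may replace $\psi_\omega$ by $\psi^J_\omega$. The same term with $\eta(\omega)M_\omega\delta_x$ in place of $\psi_\omega$ is negligible. Both remarks hold for $\omega'$ as well.

It follows that $W(x,x)$ gives a negligible contribution. We replace $\psi_\omega$ in the term with $A'$, and $\psi_{\omega'}$ in the term with $A$. Both terms are then
$$\prec N^{-1}\beta\int\|\hat g(\alpha)\|_*\,d\alpha\prec\beta/N.$$
In the Skorokhod integral we first integrate $\Phi_0$ and $\Phi_1$ in $\omega,\omega'$, and then estimate the resulting integrands. Errors which are negligible in $L^1(dw)$ are harmless, because of the convolution with $\chi_\eps$ in Lemma~\ref{sko}. In both integrands we may replace $\psi_\omega$ by $\psi_\omega^J$. In $\Phi_0$ we may also replace $W$ by $W_1+W_2$, and $|(W_1+W_2)(x,\cdot)|_6\prec1/N$ for a normalized piece by \eqref{W}. By H\"older's inequality and \eqref{Pi}, the $L^2$ norms of the integrands, summed over all cubes, are $\prec N^{-1}\beta^{1/2}\int\|\hat g(\alpha)\|_*d\alpha$. Lemma~\ref{sko} gives \eqref{claim}.
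\end{proof}

\subsection{Proof of Proposition \ref{prob}}
(a) The pointwise bound follows from Proposition~\ref{law} and \eqref{Gam}. Let $d=N^{1/50}$ and $|x-y|\gtrsim d$. Near $x$, the function $\psi=G\delta_y$ is $\prec1$ in $L^\infty$ and $\prec d^{-1/2}$ in $L^2$. So \eqref{id} with $B'=\delta_x$, \eqref{Pi} and Lemma~\ref{sko} give $G(x,y)\prec d^{-1/6}$.

We cut the kernel smoothly at the distances $1/d$ and $d$. The cutoffs are Fourier transforms of bounded measures, so they preserve bounds on $L^2$. By Young's inequality the first piece has norm $\prec d^{-1/2}$ from $L^{4/3}$ to $L^4$. The second piece has norm $\prec d$ from $L^1$ to $L^\infty$, and $\prec d^3N^{-1/10}$ on $L^2$. For the third piece these two norms are $\prec d^{-1/6}$ and $O(1)$. Interpolation gives the bound $N^{-1/600}$.

(b) The identity \eqref{id} with $B=\varphi$ and $\psi=G\delta_x$ gives the decomposition, with
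$$\zeta(x)=\kappa^{-2}\fd(\varphi P_\bullet G\delta_x),\qquad h=-\kappa^{-2}\big(\Delta\varphi+V^T\varphi+\Upsilon M^{-1}\varphi\big).$$
The bound on $h$ holds since $\|V\|\prec1$ and the kernel of $V$ decays exponentially. Let
$$c(E)=N^2\kappa^{-2}F(E/N^2),\qquad v(t)=\int c(E)e^{-itE}G\delta_x\,dE.$$
The function to be estimated is $N^{-2}\fd(\varphi v(t)+\Phi)$, where $\Phi(w)=\int c\,e^{-itE}\varphi\Pi_wG\delta_x\,dE$. By Lemma~\ref{sko}, the $L^\infty$ bound follows if
\begin{equation}\label{goal}
\|\varphi v(t)\|_2+\|\Phi\|_2\prec N^{3/2}\jp{Nt}^{-15/28}.
\end{equation}
Write $c(E)=\sum_k\eta_k((E-k^2)/2k)$ with integers $k\sim N$ and $\eta_k$ as above. Then $v(t)=\sum_k2k\,e^{-itk^2}\Psi_k(2kt)$.

By \eqref{Mbd}, we may replace $\varphi\Pi_\bullet G\delta_x$ by $M^2*(\varphi G\delta_x)$, with an error $\prec N\eps^{1/2}$ in $L^2$. Convolution with $M_\omega^2$ and with each of its $\omega$-derivatives has norm $\prec1/N$. By Proposition~\ref{return}, each $k$ therefore contributes $\prec\jp{Nt}^{-15/28}$ to $\|\Phi\|_2$. This is more than enough.

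For $|t|\leq2/N$ the bound on $v(t)$ is \eqref{mass}. For $|t_0|\geq2/N$, multiply $v$ by a Schwartz function of $N(t-t_0)$ with compactly supported Fourier transform. The summands then have boundedly overlapping time spectra. So Proposition~\ref{return} gives, for any fixed ball $\mathcal B$,
\begin{equation}\label{avg}
N\int_{|t-t_0|\leq1/N}\big(\|v\|^2_{L^2(\mathcal B)}+N^{-4}\|\partial_tv\|^2_{L^2(\mathcal B)}\big)\,dt\prec N^3\jp{Nt_0}^{-15/14}.
\end{equation}
On this interval $\int c\,e^{-itE}dE$ and its derivative are negligible. Subtract from $v$ this number times $G\delta_x$ at the energy $N^2$. The new $v$ belongs to $H^2$, and on $\mathcal B$ it solves $i\partial_tv=(H_\eps-i)v$ up to a negligible error in $L^2$. Let $\rho$ be a cutoff equal to one on the support of $\varphi$, and take $\mathcal B$ large. By \eqref{ims} and Proposition~\ref{ren}, in which $q$ is arbitrary,
$$\Big|\frac d{dt}\int\rho|v|^2\Big|\prec N\|v\|_{L^2(\mathcal B)}^2+N^{-3}\|\partial_tv\|^2_{L^2(\mathcal B)}+1.$$
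Together with \eqref{avg} this proves \eqref{goal}.

For the $L^2$ bound we use Lemma~\ref{sko} with values in $L^2(dx)$. Both integrands have norm $\prec N^{3/2}$ in $L^2(dw\,dx)$. For $\varphi v$ this follows from \eqref{mass} and the symmetry of $G$. For $\Phi$ it holds because, by \eqref{Mbd} and \eqref{ward}, the norm at each energy is $\prec N^{-1}N^{1/2}$. \qed

\section{Some useful facts}\label{sec:facts}
Given a small $\gamma>0$, we take $q>3/\gamma$ in Proposition~\ref{ren}. Then a.s., for all $x$ and all dyadic $\eps$,
\begin{equation}\label{coef}
\|\Xi_0\|_{C^{1/4}(B(x,1))}+\eps^{-\nu_0/2}\|\Xi_\eps-\Xi_0\|_{C^{1/4}(B(x,1))}\lesssim\jp x^\gamma.
\end{equation}
We say that $u\in D(H)$ and $Hu=f$ if $u,f\in L^2$, $\nabla_0u\in L^2_{loc}$, and $\fq_0(v,u)=\jp{v,f}$ for all compactly supported $v$ with $v,\nabla_0v\in L^2$. By \eqref{ims} on unit balls, for bounded real $\rho$ with $|\nabla\rho|\lesssim\jp x^{-1/2}$,
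\begin{equation}\label{cur}
|\Im\jp{\rho u,Hu}|\lesssim\|u\|_2\|\jp x^{-1/2}\nabla_0u\|_2\lesssim\|u\|_2(\|u\|_2+\|Hu\|_2).
\end{equation}
This is first proved for compactly supported $\rho$; a cutoff at radius $\varrho$ contributes $O(\varrho^{-1/2})$ and can be removed. In particular $H$ is symmetric.

The operators $H_\eps$ are essentially self-adjoint on test functions, since $|\xi_\eps|\lesssim_\eps\jp x$. For nonreal $z$, \eqref{ims} and \eqref{coef} show that every weak limit of $(H_\eps-z)^{-1}f$ solves $(H-z)u=f$. So $H$ is self-adjoint, and it is the weak, hence strong, resolvent limit of $H_\eps$. In particular it does not depend on $\gamma$. We write $\bG=(H-E-i)^{-1}$.

\begin{lemma}\label{facts}
Let $0<a\leq1/4$, and let $\gamma$ be small in terms of $a$.

{\rm (i)} For large $K_a$, the form $\|u\|^2_{\cH_a}=\fq_0(u,u)+K_a\|\jp x^{a/2}u\|_2^2$ is equivalent to $\|\nabla_0u\|_2^2+\|\jp x^{a/2}u\|_2^2$. The space $D(H)\cap\jp x^{-a/2}L^2$ is a dense subspace of $\cH_a$, and
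$$\|u\|_6+\|\jp x^{a/8}u\|_4+\|\jp H^{1/2}u\|_2\lesssim\|u\|_{\cH_a}.$$

{\rm (ii)} For $|s|\leq2$, $2\leq p,q\leq6$ and large $\lambda$, the operator $\jp x^s(H_a+\lambda)^{-1}\jp x^{-s}$ has norm $\lesssim\lambda^{\frac12-\frac3{2p}-\frac3{2q}}$ from $L^{p'}$ to $L^q$.

{\rm (iii)} For $2\leq p\leq6$ we have $\|\jp x^{-a}\bG\jp x^{-a}\|_{L^{p'}\to L^p}\lesssim\jp E^2$. For $p=4$ and $E\leq0$ this improves to $\jp E^{-1/4}$.

{\rm (iv)} We have $\|\jp x^{1/4}\bG f\|_2\lesssim\jp E\|\jp x^{1/4}f\|_2$. If $(H_\eps-E-i)u=f$ on $B(x,2)$, with $\eps$ dyadic or with $H_0=H$, then for an absolute $\alpha>0$
$$\|u\|_{C^\alpha(B(x,1))}\lesssim\jp x^{1/8}\jp E\big(\|u\|_{L^2(B(x,2))}+\|f\|_{L^2(B(x,2))}\big).$$

{\rm (v)} Given $A_0$ and $D$, we can choose $A_1,A_2$ in Section~\ref{sec:prob} so that, with $\mathcal B=B(0,N^{A_0})$, we have $\|1_{\mathcal B}(\bG-G)1_{\mathcal B}\|\lesssim N^{-D}$ for $E\in[N^2/8,8N^2]$.
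\end{lemma}
\begin{proof}
(i) The equivalence follows from \eqref{ims} and \eqref{coef}. On balls of radius $c\jp x^{-8\gamma}$ the oscillation of $Y_\eps$ is at most one. Sobolev's inequality for $e^{-Y_0}u$ on these balls gives the $L^6$ bound, and interpolation gives the $L^4$ bound. The first identity in \eqref{ims} shows that $D(H)\cap\jp x^{-a/2}L^2\subset\cH_a$, and that $\fq_0(u,u)=\jp{u,Hu}$ on this space. With $\rho^2=\min(\jp x^a,\varrho)$ and $\varrho\to\infty$, it gives $\|\jp x^au\|_2\lesssim\|H_au\|_2$. Thus $D(H_a)\subset D(H)$ continuously. This yields the density and, by interpolation, the last bound.

(ii) Let $(H_a+\lambda)u=f$, and let $\rho$ be a truncation of $\jp x^s$. Since $|\nabla\rho|\leq2\rho$, \eqref{ims} gives $\|\rho u\|_{\cH_a}^2+\frac\lambda2\|\rho u\|_2^2\leq|\jp{\rho u,\rho f}|$. Now interpolate between $L^2$ and $L^6$.

(iii) Let $R_\lambda=(H_a+\lambda)^{-1}$ and $\varpi=\lambda+E+i+K_a\jp x^a$. Then
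$$\bG=R_\lambda+R_\lambda\varpi R_\lambda+R_\lambda\varpi\bG\varpi R_\lambda.$$
We apply (ii), with $\lambda$ fixed or with $\lambda=-E$.

(iv) The first bound follows from \eqref{cur} with $\rho=\min(\jp x^{1/2},\varrho)$. For the second, note that $e^{-Y_\eps}u$ solves an equation in divergence form with real coefficients and source $e^{Y_\eps}(f+(E+i)u)$. After rescaling the balls used in (i), it is uniformly elliptic with bounded coefficients. We apply the De Giorgi--Nash--Moser estimate \cite[Theorem 8.24]{GT}, which loses only $\jp x^{C\gamma}$.

(v) Let $f,f'$ be unit vectors supported in $\mathcal B$, $u=\bG f$ and $u'=G^*f'$. Let $\iota=e^{Y_\eps-Y_0}$, and let $\rho$ be a cutoff at scale $L/10$. Test the equation of $u$ with $\rho u'/\iota$, test that of $u'$ with $\rho\iota u$, and subtract. Since $\nabla_\eps(\iota u)=\iota\nabla_0u$, each remaining term contains $\nabla\rho$ or $\Xi_\eps-\Xi_0$. By \eqref{ims} and \eqref{coef},
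$$|\jp{f',(\bG-G)f}|\lesssim N^2L^{1/2}(L^{-1}+\eps^{\nu_0/2}).$$
We choose first $A_2$ and then $A_1$.
\end{proof}

\section{Proof of Theorem \ref{lin}}\label{sec:lin}
By the Borel--Cantelli lemma, the bounds of Proposition~\ref{prob} hold a.s. for large dyadic $N$, with a loss $N^\nu$. We use this for countably many choices of the parameters.

(i) We may assume $\theta\leq1/4$. By Lemma~\ref{facts}(iii), only $E\sim N^2$ with $N$ large matters. Let $\mathcal B=B(0,N^{A_0})$ with $A_0\geq10/\theta$. By the same lemma with $a=\theta/2$, we may replace $\bG$ by $1_{\mathcal B}\bG1_{\mathcal B}$ at the cost $O(1/N)$. The operator $1_{\mathcal B}(\bG-G)1_{\mathcal B}$ has norm at most $N^{C(A_0)}$ from $L^{6/5}$ to $L^6$, by Lemma~\ref{facts}(iii) and the pointwise bound on $G$. Interpolating with Lemma~\ref{facts}(v), its norm from $L^{4/3}$ to $L^4$ is $O(1/N)$. Proposition~\ref{prob}(a) concludes the proof.

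Since $\bG^*\bG=\bG\bG^*=\Im\bG$, we also get
\begin{equation}\label{TT}
\|\bG\jp x^{-\theta}\|_{L^{4/3}\to L^2}+\|\jp x^{-\theta}\bG\|_{L^2\to L^4}\lesssim\jp E^{-\delta/2},
\end{equation}
and the same bounds hold for $\bG^*$.

(ii) We may assume that $\varphi$ is real and that $\nu$ is small. For $\jp E\sim N^2$ we shall write
$$\bG\varphi=\zeta^++\bG h^+,\qquad\|\jp xh^+\|_2\lesssim N^{-2+\nu}.$$
For bounded $N$ take $\zeta^+=0$ and $h^+=\varphi$. For large $N$ and $E<0$, take $\zeta^+=(H_{1/4}-E)^{-1}\varphi$ and $h^+=(i+K_{1/4}\jp x^{1/4})\zeta^+$. The bound then follows from Lemma~\ref{facts}(ii), and $\zeta^+$ is real.

For large $N$ and $E>0$ we use Proposition~\ref{prob}(b). It holds a.s. for all $\varphi$ at once. Indeed, $\varphi$ is a fixed cutoff times a Fourier series with rapidly decaying coefficients. We apply the proposition to the modes of frequency at most $N$, and include the remaining modes in $h$.

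Let $\varrho=N^{200}$, $h^+=1_{B(0,\varrho)}h$ and $\zeta^+=\bG(\varphi-h^+)$. By Lemma~\ref{facts}(iv), $\jp x^{1/8}\zeta^+=O(N^4)$ in $L^2\cap L^\infty$. Inside the ball we interpolate Lemma~\ref{facts}(v) with the H\"older bound. This gives
$$\zeta^+=1_{B(0,\varrho/2)}(-\kappa^{-2}\varphi+\zeta)+O(N^{-10})\quad\text{in }L^2\cap L^\infty.$$

In all cases, conjugation and the identity $\bG-\bG^*=2i\bG\bG^*$ give
$$(\bG-\bG^*)\varphi=2i\Im\zeta^++\bG(h^1+h^2),\qquad h^1=2i\Im h^+,\quad h^2=2i\bG^*\overline{h^+}.$$
The Fourier transform of $e^{-|t|}e^{-itH}\varphi$ is $-i(\bG-\bG^*)\varphi$. Let $1=\sum_N\phi_N(E)$ be a Littlewood--Paley partition, with $\phi_N$ supported in $N^2/4\leq|E|\leq4N^2$ for $N\geq2$. With $z=E+i$ we define
$$(Z_N,\,y_N,\,f_N^j)(t)=\frac1{2\pi i}\int\phi_N(E)e^{-itz}\big(2i\Im\zeta^+,\ \bG(h^1+h^2),\ -h^j\big)\,dE.$$
Then the series and the equation for $y_N$ hold.

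The function $\Im\kappa^{-2}$ is a symbol of order $-3/2$ in $E$, so it contributes $O(N^{-1}\jp{N^2t}^{-1})$ to $Z_N$. Hence Proposition~\ref{prob}(b) gives the bounds on $Z_N$ without the weight. By \eqref{TT} and Plancherel's theorem, in $L^2(\R;L^2)$ we have $e^{-t}f^1_N=O(N^{-1+\nu})$, while $e^{-t}f_N^2$ and $e^{-t}y_N$ are $O(N^{-1-\delta+\nu})$. Each time derivative costs $N^2$. The equation gives
$$\sup_t\|e^{-t}y_N\|_2^2\leq2\|e^{-t}y_N\|_{L^2_{t,x}}\|e^{-t}f_N\|_{L^2_{t,x}}\lesssim N^{-2-\delta+2\nu}.$$
Since $Hy_N=i\partial_ty_N-f_N$, we get $|\jp{y_N,Hy_N}|\lesssim N^{-\delta+2\nu}$ on $[0,T]$. By Lemma~\ref{facts}(iv), all these functions are $O(N^C)$ after multiplication by $\jp x^{1/8}$. By interpolation the weight $\jp x^a$ costs only $N^{Ca}$. Since $\nu$ is arbitrary, the proof is complete. \qed

\section{Modified energy and a priori bounds}\label{sec:energy}
Fix $T>0$, a small $\theta>0$, and $\sigma=\delta/6$. We use the spaces
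$$X^s=\jp x^{\theta}L^4_xH^s_t,\qquad Y^s=\jp x^{-\theta}L^{4/3}_xH^s_t+L^2_xH^s_t.$$
We denote by $X^s(I)$ the space of restrictions to an interval $I=[t_0,t_1]\subset[0,T]$.

\begin{lemma}\label{kato}
Let $0\leq s<1/2$. If $(i\partial_t-H)v=f$ on $I$, then
$$\|v\|_{X^{s+3\sigma}(I)}+\sup_I\|v\|_2\lesssim\|\jp H^sv(t_0)\|_2+\|1_If\|_{Y^s}.$$
\end{lemma}
\begin{proof}
By Minkowski's inequality, $L^2_EL^4_x\subset L^4_xL^2_E$ and $L^{4/3}_xL^2_E\subset L^2_EL^{4/3}_x$. After conjugation by $e^{-t}$, the Duhamel operator is the Fourier multiplier $-\bG$ in time. So Theorem~\ref{lin}(i) and \eqref{TT} apply to it. For a time cutoff $\rho$, the Fourier transform of $\rho(t)e^{-itH}v_0$ is $\hat\rho(E-H)v_0$, and \eqref{TT} gives
$$\|\jp x^{-\theta}\hat\rho(E-H)v_0\|_4\lesssim\jp E^{-3\sigma}\|(H-E-i)\hat\rho(E-H)v_0\|_2.$$
We integrate in $E$ using the spectral theorem. The bound in $L^\infty_tL^2_x$ follows by duality.
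\end{proof}

We take $\nu=\sigma^2/10$ in Theorem~\ref{lin}, then $a$ small, and then $\theta$ small in terms of $a$. Let $Z,y,f$ be the sums of $Z_N,y_N,f_N$ over $N\leq N_1$. All bounds will be uniform in $N_1$. Since $15/28>1/2$, on $[0,T]$ we have
\begin{gather}
\|Z_N(t)\|_\infty+N^{-2}\sum_{N'\leq N}\|\partial_tZ_{N'}(t)\|_\infty\lesssim N^{-1-\frac1{50}}\,t^{-\frac{15}{28}},\label{Z1}\\
\|\jp x^aZ_N\|_{L^4_xL^\infty_t}\lesssim N^{-1/5},\qquad\|Z\|_{L^\infty_xH_t^{1/2-\sigma}}+\|1_If\|_{Y^{1/2-\sigma}}\lesssim1.\label{Z2}
\end{gather}
For the first bound in \eqref{Z2} we used $\sup_t|Z_N|^4\lesssim N^2\int(|Z_N|^4+|\partial Z_N|^4)\,dt$. For the last one we used that $1_I$ is a multiplier on $H^{1/2-\sigma}$.

Let $\mathcal G_n(u)=\frac12\int_0^{|u|^2}\frac{r\,dr}{1+r/n}$, whose real gradient is $F_n$. Uniformly in $n$,
\begin{equation}\label{Gn}
\begin{gathered}
|F_n'(u)|^2+|F_n(u)|^{4/3}\lesssim\mathcal G_n(u)\leq|u|^4,\\
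\mathcal G_n(u+v)+|F_n(u)||v|\lesssim\mathcal G_n(u)+\mathcal G_n(v).
\end{gathered}
\end{equation}
For $w_0\in D(H)\cap\cH_a$ consider
\begin{equation}\label{weq}
i\partial_tw=Hw+F_n(u)+f,\qquad u=w+Z,\qquad w(0)=w_0+y(0).
\end{equation}
Since $F_n$ is globally Lipschitz on $L^2$, this problem has a unique solution, and $w\in C^1([0,T];L^2)\cap C([0,T];D(H))$ (see \cite[Section 6.1]{Pa}).

\begin{prop}\label{apriori}
We have $\|w\|_{L^\infty_t\cH_a}+\|\jp x^\theta w\|_{L^4_xL^\infty_t}\leq C$ on $[0,T]$. The constant is independent of $n$ and $N_1$, and is uniform for $w_0$ bounded in $\cH_a$.
\end{prop}
\begin{proof}
Let
$$\fE(t)=1+\sup_{s\leq t}\Big(\|w(s)\|_{\cH_a}^2+\int\mathcal G_n(w(s))\Big).$$
We differentiate $\int\min(\jp x^a,\varrho)|w|^2$, using \eqref{cur} and $\Im\bar wF_n(u)=-\Im\bar ZF_n(u)$. For fixed $n$, letting $\varrho\to\infty$ shows that $\fE(T)<\infty$. By \eqref{Z2} and \eqref{Gn}, it then gives the uniform bound
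\begin{equation}\label{weight}
\|\jp x^{a/2}w(t)\|_2^2\lesssim\fE(t)^{3/4}+\int_0^t\fE.
\end{equation}

\step{First step: regularity in time.}
Let $s<t$. We pair \eqref{weq} with the fixed vector $d=w(t)-w(s)$ and integrate over $[s,t]$. By Lemma~\ref{facts}(i) and \eqref{Gn},
$$\|d\|_2^2\lesssim(t-s)\fE(t)+(t-s)^{1/2}\|d\|_2\|f\|_{L^2_{t,x}}.$$
Hence
\begin{equation}\label{hold}
\|w(t)-w(s)\|_2\lesssim(t-s)^{1/2}\fE(t)^{1/2}.
\end{equation}

\step{Second step: dispersive bounds in terms of $\fE$.}
We claim that
\begin{equation}\label{disp}
\|w\|_{X^{1/2+\sigma}([0,t])}+\|\jp x^\theta w\|_{L^4_xL^\infty(0,t)}\lesssim\fE(t)^{\frac12+\frac1\sigma}.
\end{equation}
Let $I=[t_0,t_0+\ell]\subset[0,t]$, $\fE=\fE(t)$ and $B(I)=\|1_IF_n(u)\|_{Y^{1/2-2\sigma}}$. By Lemmas~\ref{kato} and \ref{facts}(i), $\|w\|_{X^{1/2+\sigma}(I)}\lesssim\fE^{1/2}+B(I)$. With $\alpha=4\sigma/(1+4\sigma)$, we have for each $x$ the interpolation inequality
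$$\sup_I|w|\lesssim|w(t_0)|+\|w\|_{C^\sigma(I)}^{1-\alpha}\|w\|_{L^4(I)}^\alpha.$$
We use $H^{1/2+\sigma}\subset C^\sigma$ and the weighted $L^4$ bound of Lemma~\ref{facts}(i). For $\theta\leq\alpha a/16$ we get
$$\|\jp x^\theta w\|_{L^4_xL^\infty(I)}\lesssim\fE^{1/2}+B(I).$$
Let $[\,\cdot\,]$ be the Gagliardo seminorm of $H^{1/2-\sigma}(I)$. For each $x$,
$$\|1_IF_n(u)\|_{H_t^{1/2-2\sigma}}\lesssim\ell^\sigma\sup_I|u|^2\,\Big(\sup_I|u|+[w]+[Z]\Big).$$
By \eqref{Z2}, the first two terms belong to $\jp x^{-\theta}L_x^{4/3}$ and the third to $L^2_x$. Splitting $\R^3$ according to which term is the largest, we obtain
$$B(I)\lesssim\ell^\sigma(\fE^{1/2}+B(I))^3.$$
Since $F_n(u)\in H^1_tL^2_x$, the quantity $B(I)$ is continuous in $\ell$ and vanishes at $\ell=0$. Hence $B(I)\leq\fE^{1/2}$ for $\ell\leq c\,\fE^{-1/\sigma}$. Summing over a partition gives $B([0,t])\lesssim\fE^{1/2+1/\sigma}$, and \eqref{disp} follows.

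\step{Third step: the modified energy.}
The equation gives
\begin{equation}\label{energy}
\frac d{dt}\Big(\frac12\jp{w,Hw}+\int\mathcal G_n(u)\Big)=-\Re\jp{f,\partial_tw}+\Re\jp{F_n(u),\partial_tZ}.
\end{equation}
We integrate over $[0,t]$ and treat both terms as Young integrals. For each $N$, divide $[0,t]$ into $J=\lceil N^2t\rceil$ equal intervals with endpoints $t_j$. On each of them
$$\int_{t_j}^{t_{j+1}}\jp{f_N,\partial_tw}=\jp{f_N(t_{j+1}),w(t_{j+1})-w(t_j)}-\int_{t_j}^{t_{j+1}}\jp{\partial_tf_N,w-w(t_j)}.$$
By \eqref{hold} and Theorem~\ref{lin}, $f_N^2$ contributes $O(N^{-\delta/2}\fE(t)^{1/2})$ and $f^1_N$ contributes $O(N^\nu\fE(t)^{1/2})$. By \eqref{disp} and duality in time, the contribution of $f_N^1$ is also $O(N^{\nu-2\sigma}\fE(t)^{1/2+1/\sigma})$. The geometric mean of these two bounds, with weight $\sigma/4$ on the second, is $N^{\nu-\sigma^2/2}\fE(t)^{3/4}$. This is summable in $N$.

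For the last term in \eqref{energy} we set
$$\Phi_N(s,v)=\int\big(\mathcal G_n(v+Z_{\leq N}(s))-\mathcal G_n(v+Z_{<N}(s))\big)\,dx.$$
Then $\Re\jp{F_n(u),\partial_tZ}(s)=\sum_N(\partial_s\Phi_N)(s,w(s))$. Let $v,v'$ be values of $w$ at two times in $[s-N^{-2},s]$. By \eqref{Gn}, \eqref{hold} and \eqref{Z1},
$$|\partial_s\Phi_N(s,v)-\partial_s\Phi_N(s,v')|+N^2|\Phi_N(s,v)-\Phi_N(s,v')|\lesssim N^{-\frac1{50}}s^{-\frac{15}{28}}\fE(s).$$
So we may freeze $w$ at $t_j$ on $[t_j,t_{j+1}]$, with a total error $O(N^{-1/50}\int_0^ts^{-15/28}\fE\,ds)$. After summation by parts, the frozen integral equals
$$\Phi_N(t,w(t_{J-1}))-\Phi_N(0,w(0))+\sum_{j=1}^{J-1}\big(\Phi_N(t_j,w(t_{j-1}))-\Phi_N(t_j,w(t_j))\big).$$
The sum obeys the same bound as the error. The first two terms are $O(N^{-1/5}\fE(t)^{3/4})$ by \eqref{Z2}. Summing in $N$ and adding \eqref{weight}, we arrive at
$$\fE(t)\lesssim1+\fE(t)^{3/4}+\int_0^ts^{-15/28}\fE(s)\,ds.$$
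Gronwall's lemma bounds $\fE(T)$, and \eqref{disp} gives the remaining estimate.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}
Since $H$ is real, it is enough to consider $t\in[0,T]$.

\subsection{Uniqueness}
Let $F$ be $F_n$ or $F_\infty(u)=|u|^2u$. Let $u,u'\in C([0,T];L^2)$ be bounded by $\mathcal M$ in $\jp x^{-\theta}L^4_xL_t^\infty$, and suppose that $r=u-u'$ solves
$$(i\partial_t-H)r=F(u)-F(u')+e,\qquad e\in Y^0.$$
The right-hand side belongs to $Y^0$, so $r\in X^{3\sigma}([0,T])$. By Lemma~\ref{kato} and the inequality $\|r\|_{L^2(I)}\lesssim|I|^{3\sigma}\|r\|_{H^{3\sigma}}$,
$$\|r\|_{X^{3\sigma}(I)}+\sup_I\|r\|_2\lesssim\|r(t_0)\|_2+\|e\|_{Y^0}+|I|^{3\sigma}\mathcal M^2\|r\|_{X^{3\sigma}(I)}.$$
Iterating over short intervals, we get
\begin{equation}\label{lip}
\|r\|_{X^0([0,T])}+\sup_{[0,T]}\|r\|_2\leq C(\mathcal M)\big(\|r(0)\|_2+\|e\|_{Y^0}\big).
\end{equation}
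This holds for every small $\theta>0$, and so it proves uniqueness in the class \eqref{class}.

\subsection{Convergence of the approximate solutions}
Let $u_n$ be the $L^2$ solution of $i\partial_tu=Hu+F_n(u)$ with datum $u_0$. Strong resolvent convergence and the Lipschitz bound on $F_n$ give $u_{n,\eps}\to u_n$ in $C([0,T];L^2)$.

In \eqref{weq}, the function $v=w-y$ solves $(i\partial_t-H)v=F_n(v+y+Z)$. Let $N_1\to\infty$, and approximate $w_0$ in $\cH_a$ by elements of $D(H)\cap\cH_a$. Since $y+Z\to e^{-itH}\varphi$, we get $w+Z\to u_n$ in $C([0,T];L^2)$. By Proposition~\ref{apriori}, Theorem~\ref{lin} and \eqref{Z2}, uniformly in $n$,
\begin{equation}\label{unif}
\|u_n-e^{-itH}\varphi\|_{L^\infty_t\cH_a}+\|\jp x^\theta u_n\|_{L^4_xL^\infty_t}+\|u_n\|_{L^\infty_tL^6_x}\leq C.
\end{equation}
We have $|F_n(u)-F_\infty(u)|\leq n^{-1/4}|u|^{7/2}$. Therefore
$$\|F_n(u_n)-F_\infty(u_n)\|_{Y^0}\lesssim n^{-1/4}\|\jp x^\theta u_n\|^2_{L^4_xL^\infty_t}\|u_n\|_{L^6_{t,x}}^{3/2}\lesssim n^{-1/4}.$$
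By \eqref{lip}, $u_n$ converges to some $u$ in $C([0,T];L^2)\cap X^0([0,T])$, and $F_n(u_n)\to|u|^2u$ in $Y^0$. So $u$ solves \eqref{NLS} and satisfies \eqref{unif}. The Lipschitz dependence on $w_0$ follows from \eqref{lip}. \qed

\section{Proof of Proposition \ref{ren}}\label{sec:ren}
The construction is that of \cite{GUZ,MvZ,MO}. We go through it because we need a rate of convergence. Let $\mathcal L=(1-\Delta)^{-1}$ and let $\circ$ be Bony's resonant product. Dropping the index $\eps$, we set
\begin{gather*}
X=-\mathcal L\xi_\eps,\qquad\tau_2=|\nabla X|^2-\E|\nabla X|^2,\qquad X'=\mathcal L\tau_2,\qquad\tau_3=\nabla X\cdot\nabla X',\\
\tau_4=|\nabla X'|^2-\E|\nabla X'|^2,\qquad\tau_5=X\circ\tau_3-\E(X\circ\tau_3),\\
c_\eps=\E|\nabla X|^2+\E|\nabla X'|^2+4\E(X\circ\tau_3).
\end{gather*}

\step{First step: stochastic estimates.}
Let $s_\alpha(p)=\jp p^{-\alpha}$. Up to logarithms, which we omit, $s_\alpha*s_\beta\lesssim s_{\alpha+\beta-3}$ when $\alpha,\beta\leq3<\alpha+\beta$. By hypercontractivity, a stationary field in a fixed chaos with spectral density $O(s_{3+2\alpha})$ belongs locally to $C^{\alpha-}$, with all moments.

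The density of $X$ is $O(s_4)$, and that of $\tau_2$ is $O(s_2*s_2)=O(s_1)$. The field $\nabla X'$ has density $O(s_3)$. Up to a constant and to the mollifiers, its kernel is
$$\mathbf a(k_1,k_2)=\frac{(k_1+k_2)\,(k_1\cdot k_2)}{\jp{k_1+k_2}^2\jp{k_1}^2\jp{k_2}^2}.$$
The third chaos of $\tau_3$ has density $O(s_2*s_3)=O(s_2)$. The kernel of its first chaos is a multiple of $\int\hat\chi(\eps k)^2\jp k^{-2}k\cdot\mathbf a(k,p)\,dk$. Replacing $(k+p)\jp{k+p}^{-2}$ by $k\jp k^{-2}$ produces an odd integrand, and the error is $O(s_3*s_1)=O(s_1)$. So this density is also $O(s_2)$.

The fourth chaos of $\tau_4$ has density $O(s_3*s_3)$. By the Cauchy--Schwarz inequality, the kernel of its second chaos is $O(s_{3/2}(k_1)s_{3/2}(k_2))$. So $\tau_4$ has density $O(s_3)$.

The symbol $\varpi(k,k')$ of $\circ$ is supported in $\jp k\sim\jp{k'}$, and $\varpi(-k,k+p)=1+O(\min(1,|p|/\jp k))$. The terms of $\tau_5$ in which $X$ is not contracted thus have density $O(s_3)$. Contracting $X$ with the factor $\nabla X$ gives, again by oddness, the kernel $\mathbf a$ times a logarithm. Contracting $X$ with $X'$ gives, with $p=k_1+k_2$, a kernel bounded by
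$$s_1(k_1)s_1(k_2)\int_{\jp k\gtrsim\jp p}s_3(k)s_1(k+k_2)\,dk\lesssim s_1(k_1)s_{3/2}(k_2)s_{1/2}(p).$$
So $\tau_5$ has density $O(s_3)$. The same bounds show that the last two terms of $c_\eps$ are $O(\log^2\eps)$, which gives \eqref{ceps}.

All these integrals still converge if one factor $\hat\chi(\eps k)$ is replaced by the even function $\hat\chi(\eps k)-\hat\chi(\eps'k)$, which is $O((\eps|k|)^{\nu_0})$ for $\eps'\leq\eps$. This costs $O(\nu_0)$ derivatives. Hence, for small $\nu_0$, the family $(X,X',\tau_3,\tau_4,\tau_5)$ converges at rate $\eps^{\nu_0}$, with all moments, locally in
$$C^{0.49}\times C^{0.99}\times C^{-0.51}\times C^{-0.01}\times C^{-0.01}.$$

\step{Second step: the coefficients.}
Let $S$ be a mollification of $X'$ at a small fixed scale, and $Y=X+X'-S$. The field $X$ is Gaussian, and $X'-S$ is a small element of the second chaos. Choosing the scale in terms of $q$, we ensure that $\exp(\sup_Q|Y|)$ has as many bounded moments as we need.

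Let $\Theta=e^{2Y}(\xi_\eps+c_\eps-\Delta Y-|\nabla Y|^2)$. A computation gives
$$\Theta=-2e^{2Y}\big(\tau_3-2\E(X\circ\tau_3)\big)-e^{2Y}\big(\tau_4+X+X'-\Delta S-|\nabla S|^2\big)+\nabla S\cdot\nabla e^{2Y}.$$
The only singular product is $e^{2Y}\circ\tau_3$. By the paralinearization lemma \cite[Lemma 2.7]{GIP}, applied after localization, the map
$$(Y,\tau)\mapsto e^{2Y}\circ\tau-2e^{2Y}(Y\circ\tau)$$
is locally Lipschitz from $C^{0.49}\times C^{-0.51}$ to $C^{0.47}$, with constants polynomial in the norms and in $e^{\sup|Y|}$. Moreover $Y\circ\tau_3-\E(X\circ\tau_3)=\tau_5+(X'-S)\circ\tau_3$. Hence $\Theta$ converges at rate $\eps^{\nu_0}$, locally in $C^{-2/3}$, with the required moments.

Finally, integration by parts shows that the form of $H_\eps$ is $\int\overline{\nabla_\eps u}\cdot\nabla_\eps v+\Theta\,e^{-2Y}\bar uv$. We write $\Theta=\mathcal L\Theta-\operatorname{div}\nabla\mathcal L\Theta$, and take $b^0=e^{-2Y}\mathcal L\Theta$ and $b=e^{-2Y}\nabla\mathcal L\Theta$. \qed

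\end{document}
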